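# ℚ-homology planes with moduli, and the rigidity of rational cuspidal curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the rigidity conjecture of Flenner and Zaidenberg by constructing smooth ℚ-acyclic surfaces of log general type that vary in moduli. For this class of surfaces we also disprove the weak rigidity conjecture, Palka's Negativity Conjecture, and the conjectures of tom Dieck–Petrie and of Koras, and we prove the Finiteness Conjecture for core graphs. Finally, we show that weak rigidity implies negativity for complements of rational cuspidal plane curves and for ℤ-acyclic surfaces. With the work of Palka and Pełka, this completes the classification of unobstructed rational cuspidal curves with complement of log general type.

## 1. Introduction

We work over $\mathbb C$. In [AGLM], free curves obtained from Kummer covers were used to refute several conjectures of Dimca and Sticlaru. The conjecture left open there, that every rational cuspidal plane curve is free or nearly free, has since been proved by Zhang [Zh]. Behind these questions lies the problem of classifying rational cuspidal curves and deciding whether they are rigid in the classical sense (cf. [AGLM, Remark 2.3]).

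The standard approach to this problem goes through the complement of the curve. It is a *ℚ-homology plane*: a smooth surface $U$ with $H_i(U,\mathbb Q)=0$ for $i>0$. Those not of log general type are well understood. So let $U$ be of log general type, let $(X,D)$ be its minimal simple normal crossing (snc) completion, and put
$$p(U)=K_X\cdot(K_X+D)=\chi\big(T_X(-\log D)\big).$$
The main conjectures on these surfaces, as collected in [Pe, §1], are the following.

- **(R) Rigidity** (Flenner–Zaidenberg [FZ], [Za]). The surface is rigid and unobstructed: $H^i(X,T_X(-\log D))=0$ for all $i$.
- **(W) Weak rigidity.** $p(U)=0$.
- **(N) Negativity** (Palka [Pa, 4.7]). $\kappa(2K_X+D)=-\infty$.
- **(L) Lines and conics** (tom Dieck–Petrie). There is a birational morphism $\tau:X\to\mathbb P^2$ such that $\tau_*D$ is a sum of lines and conics.
- **(K) Koras' conjecture.** $|\operatorname{Aut}U|\le 6$.
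- **(F) Finiteness.** Only finitely many core graphs of $D$ occur (see §2).

**Previous results.** Flenner and Zaidenberg verified (R) in many cases [FZ]. Tono bounded the number of maximal twigs of $D$ [To], and Palka proved (F) for complements of plane curves [Pa]. Palka and Pełka classified the rational cuspidal curves whose complements satisfy (N) [PP1, PP2]. Pełka classified all $U$ satisfying (N), which included all known examples, and showed that they satisfy the other five conjectures [Pe]. Under the weaker hypothesis (W), classifications were known for special types, such as tricuspidal curves of degree $d$ with maximal multiplicity $d-4$ [Fe].

We settle all six conjectures as stated.

**Theorem A.** *Conjectures (R), (W), (N), (L) and (K) are false. More precisely, the following ℚ-homology planes of log general type exist.*

1. *For each $k\ge1$, a smooth family $U_{k,t}$, $t\in\mathbb C\setminus\{0,\pm1\}$, with $|H_1(U_{k,t},\mathbb Z)|=8(k+2)$, such that $U_{k,t}\cong U_{k,t'}$ only if $t'\in\{\pm t,\pm t^{-1}\}$. These surfaces satisfy (W), violate (N), and have*
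$$h^1(T_X(-\log D))=h^2(T_X(-\log D))\ge1.$$
2. *For all $a,b\ge2$, a surface with $H_1(U,\mathbb Z)\cong\mathbb Z/a\oplus\mathbb Z/b$ and $p(U)=1$ which violates (L).*
3. *A surface with $p(U)=2$ and $|\operatorname{Aut}U|\ge24$.*

**Theorem B.** *Conjecture (F) is true. For every ℚ-homology plane of log general type, the core of $D$ has at most $22$ components.*

By Theorem A(1), condition (W) implies neither (R) nor (N) in general. It does imply them in the two cases of most interest.

**Theorem C.** *Let $U$ be of log general type, and suppose that $U$ is either ℤ-acyclic or the complement of a rational cuspidal plane curve. Then (W), (N), (R) and the condition $H^2(T_X(-\log D))=0$ are equivalent for $U$.*

For a plane curve, (W) depends only on the degree and the types of the cusps. Following [Or], put $\bar M_q=\sum_j(m_j-1)+s_q-1$ for a cusp $q$. Here $(m_j)$ is the multiplicity sequence, and $s_q$ is the number of blow-ups in the minimal embedded resolution centred at the intersection of two exceptional curves.

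**Corollary D.** *Let $C$ be a rational cuspidal plane curve of degree $d$ with complement of log general type. Then $\sum_q\bar M_q=3d-9$ if and only if $C$ is on the list of [PP2, Theorem 1.2]. Likewise, every ℤ-acyclic surface of log general type with $p(U)=0$ is on the list of [Pe].*

We do not decide whether (W) always holds in these two classes. Theorem A shows that a proof must use more than ℚ-acyclicity.

Our examples use the method of cutting cycles due to tom Dieck and Petrie [tDP]. Theorems B and C use Palka's idea of running the minimal model program for $K_X+\frac12D$, and the estimate in §5 extends his argument for plane curves [Pa].

## 2. Preliminaries

An *$n$-curve* is a smooth rational curve of self-intersection $n$. For a reduced divisor $D$, write $\#D$ for its number of components. A *twig* of $D$ is a chain $T_1+\dots+T_n$ of smooth rational components with $T_1\cdot(D-T_1)=1$ and $T_j\cdot(D-T_j)=2$ for $j\ge2$. The curve $T_1$ is its *tip*. A *$(-2)$-twig* is a twig consisting of $(-2)$-curves.

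The *core* of $D$ consists of the components lying in no twig. The *core graph* is the unweighted dual graph with each maximal twig collapsed to a vertex. An snc tree is *minimal* if each of its $(-1)$-curves has at least three neighbours.

We use the following known facts about a ℚ-homology plane $U$ of log general type with minimal completion $(X,D)$.

- **(P1)** $U$ is affine and $X$ is rational. The divisor $D$ is a tree of smooth rational curves whose classes form a basis of $\operatorname{Pic}(X)\otimes\mathbb Q$ [Fu, GP].
- **(P2)** The minimal completion is unique, so isomorphisms extend to it [Pe, Lemma 2.1].
- **(P3)** $U$ contains no curve isomorphic to $\mathbb A^1$ [MT].
- **(P4)** $H^0(T_X(-\log D))=0$, and $\chi(T_X(-\log D))=p(U)=h^0(2K_X+D)$ [FZ], [Pa, 4.3].
- **(P5)** $D$ has at most $17$ maximal twigs [To, 4.4].
- **(P6)** $p(U)\le4$, and at most $2(5-p(U))$ tips of $D$ are $(-2)$-curves.

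Fact (P6) is a standard consequence of (P3) and the logarithmic Bogomolov–Miyaoka–Yau inequality [KNS]. These give
$$(K_X+D)^2+\sum_Te(T)\le3,$$
where $T$ runs over the maximal twigs and $e(T)=|\det(T-T_1)/\det T|>0$ is the ratio of intersection determinants. One has $(K_X+D)^2=p(U)-2$, and $e(T)\ge\frac12$ when $T_1^2=-2$.

**Lemma 2.1.** *Let $X$ be a smooth projective rational surface. Let $D$ be an snc tree of rational curves whose classes form a basis of $\operatorname{Pic}(X)\otimes\mathbb Q$. Then $U=X\setminus D$ is a ℚ-homology plane, and $H_1(U,\mathbb Z)\cong\operatorname{Pic}(X)/\langle\text{components of }D\rangle$.*

*Proof.* By duality, $H_i(U)\cong H^{4-i}(X,D)$. The divisor $D$ is connected, and $H^1(D)=H^1(X)=H^3(X)=0$. So the only possibly nonzero reduced homology groups are $H_2(U)$ and $H_1(U)$, the kernel and cokernel of $H^2(X)\to H^2(D)$. This map is the transpose of the finite-index inclusion $H_2(D)\to H_2(X)=\operatorname{Pic}X$. ∎

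**Lemma 2.2.** *Let $\pi:X\to S$ be a birational morphism of smooth projective surfaces. Let $B\subset S$ be a reduced curve whose points all have multiplicity at most two, and let $B'$ be its proper transform. Then $2K_X+B'-\pi^*(2K_S+B)$ is effective.*

*Proof.* For one blow-up at a point of multiplicity $m\le2$, the difference is $2-m$ times the exceptional curve. Multiplicities of proper transforms do not increase, so induction applies. ∎

In particular, $\kappa(2K_X+D)$ does not depend on the snc completion. We also recall that if $\pi$ is a composition of blow-ups at nodes of the successive reduced total transforms of $B$, then
$$K_X+(\pi^*B)_{\rm red}=\pi^*(K_S+B).\tag{2.1}$$

## 3. Proof of Theorem A

### 3.1. Two conics and four concurrent lines

Fix $t\neq0,\pm1$ and consider the smooth conics
$$C_1:\ tz^2=(1+t)^2xy,\qquad C_2:\ (z-x-y)^2=(y-tx)(y-t^{-1}x).$$
They meet transversally at the four points
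$$p_1=(0:1:0),\quad p_2=(1:0:0),\quad p_3=(1:t:1+t),\quad p_4=(t:1:1+t).$$
The point $O=(0:0:1)$ lies on neither conic. The lines $L_i=\overline{Op_i}$ are
$$x=0,\qquad y=0,\qquad y=tx,\qquad y=t^{-1}x.$$
The equations show that $L_1,L_2$ are tangent to $C_1$ at $p_1,p_2$ and transversal to $C_2$. Likewise, $L_3,L_4$ are tangent to $C_2$ at $p_3,p_4$ and transversal to $C_1$.

Blow up $O$, each $p_i$, and the infinitely near point of $L_i$ over each $p_i$. Call the resulting surface $S$, and keep the same names for proper transforms. Let $h,e_0,e_i,v_i$ be the corresponding orthogonal basis of $\operatorname{Pic}S$. Over $p_i$ lie a $(-2)$-curve $E_i=e_i-v_i$ and a $(-1)$-curve $V_i=v_i$. Moreover,
$$L_i=h-e_0-e_i-v_i,\qquad C_1=2h-\sum_{i=1}^4e_i-v_1-v_2,\qquad C_2=2h-\sum_{i=1}^4e_i-v_3-v_4.$$
It follows that the divisors
$$F_1=2C_1+L_3+E_3+L_4+E_4,\qquad F_2=2C_2+L_1+E_1+L_2+E_2$$
both belong to $|-2K_S|$. They are disjoint, and each is a star of five $(-2)$-curves centred at the conic.

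Put $B=(F_1)_{\rm red}+(F_2)_{\rm red}+V_1$. The curve $V_1$ meets $C_1,L_1,E_1$. Thus $B$ is a connected snc divisor with eleven components and exactly one cycle, formed by $V_1,L_1,C_2,E_1$.

Let $\pi:X\to S$ be the blow-up of the point $L_1\cap C_2$, followed by $k-1$ blow-ups at the infinitely near points of $L_1$ over it. Denote the exceptional curves, in order, by $G_1,\dots,G_k$. Set
$$D=(\pi^*B)_{\rm red}-G_k,\qquad U_{k,t}=X\setminus D.$$
Then $D$ is a tree with $10+k=\rho(X)$ components. Four of them are described in the table, and all the others are $(-2)$-curves.

| Component | Self-intersection | Neighbours in $D$ |
|---|---|---|
| $V_1$ | $-1$ | $C_1,\ L_1,\ E_1$ |
| $C_1$ | $-2$ | $V_1,\ L_3,\ E_3,\ L_4,\ E_4$ |
| $C_2$ | $-3$ | $E_1,\ L_2,\ E_2$, and $G_1$ if $k\ge2$ |
| $L_1$ | $-k-2$ | $V_1$ |

In particular, $D$ is minimal.

**Homology.** Modulo the components of $D$, we have $e_i=v_i$ for $1\le i\le4$ and $v_1=0$. The $k$ new total exceptional classes all become equal to one class $g$. The remaining relations are
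$$h-e_0=kg=2v_2=2v_3=2v_4,\qquad 2h=2v_2+v_3+v_4=v_2+2v_3+2v_4+g.$$
Eliminate $e_0$ and $v_2=v_3+v_4+g$. This leaves generators $g,v_3,v_4,h$ with relations
$$(k+2)g=0,\qquad 2v_3=kg,\qquad 2v_4=kg,\qquad 2h=kg+v_3+v_4.$$
The group has order $8(k+2)$, so Lemma 2.1 applies.

**Log general type.** By (2.1) and $K_S\equiv-\frac12F_1$,
$$K_X+D\equiv\pi^*\Big(\tfrac12(L_3+E_3+L_4+E_4)+(F_2)_{\rm red}+V_1\Big)-G_k.$$
The coefficient of $G_k$ on the right is $(k+1)-1>0$. So the right side is effective, and its support contains that of $\pi^*(F_2+V_1)$. The latter divisor is effective with square $3$, hence big. Therefore $K_X+D$ is big.

**Conditions (W) and (N).** We have $K_X^2=-k$ and $K_X\cdot D=k$, so $p(U_{k,t})=0$. On the other hand,
$$2(2K_S+B)\sim2B-F_1-F_2\ge0.$$
Lemma 2.2 gives $h^0(4K_X+2D)>0$, so (N) fails.

**Moduli.** By (P2), an isomorphism $U_{k,t}\to U_{k,t'}$ extends to the completions. It preserves $C_1$, the only component with five neighbours, and $V_1$, the only $(-1)$-curve of $D$.

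Use the coordinate $w=z/((1+t)x)$ on $C_1$. The curve $V_1$ meets $C_1$ at $w=\infty$, and the other four neighbours meet it at $\pm1,\pm t^{-1}$. We obtain an affine map of $\mathbb C$ sending $\{\pm1,\pm t^{-1}\}$ to $\{\pm1,\pm t'^{-1}\}$. It preserves the barycentre, so it is linear. Hence $t'\in\{\pm t,\pm t^{-1}\}$.

The centres of all the blow-ups vary algebraically with $t$, so the pairs $(X,D)$ form a smooth family with relative snc boundary. We have just shown that this family is not trivial near any $t$. Thus $H^1(T_X(-\log D))\ne0$ for every $t$. Since $p(U_{k,t})=0$, (P4) gives $h^2=h^1$. This proves (1).

### 3.2. Two nodal cubics

Resolve the nine infinitely near base points of the pencil $y^2=x^3-3x+s$. This gives a rational elliptic surface $S$ with
$$S\setminus\mathbb A^2=\Sigma+W.$$
Here $\Sigma$ is a section with $\Sigma^2=-1$, and $W$ is the reduced fibre at infinity, a tree of nine $(-2)$-curves. These ten curves form a ℤ-basis of $\operatorname{Pic}S$. The fibres $N_\pm\in|-K_S|$ over $s=\pm2$ are irreducible with one node.

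Blow up the node of $N_+$, and then blow up $a-2$ more times along one of its branches. The successive exceptional curves have multiplicities $2,3,\dots,a$ in the total transform of $N_+$. Let $A_+$ be the last one. Do the same for $N_-$ with $b$ in place of $a$, obtaining $A_-$. Let $\pi:X\to S$ be the composition, and put
$$B=\Sigma+W+N_++N_-,\qquad D=(\pi^*B)_{\rm red}-A_+-A_-.$$

Then $D$ is a rational snc tree with $\rho(X)$ components. Its only $(-1)$-curve is $\Sigma$, which has three neighbours, so $D$ is minimal. Modulo the components of $D$, the group $\operatorname{Pic}X$ is generated by $A_\pm$ with relations $aA_+=bA_-=0$. By Lemma 2.1, $U=X\setminus D$ is a ℚ-homology plane with the stated first homology.

By (2.1),
$$K_X+D\equiv\Sigma+W+\big(\tfrac12\pi^*N_+-A_+\big)+\big(\tfrac12\pi^*N_--A_-\big).$$
Both brackets are effective. The divisor $\Sigma+W$ is the support of the pullback of the line at infinity, so it is big. Hence $U$ is of log general type. Also
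$$p(U)=K_S\cdot(K_S+B)+2=1.$$

Let $N'_\pm\subset D$ be the proper transforms of $N_\pm$. Since $2K_S+N_++N_-\sim0$, Lemma 2.2 shows that $|2K_X+N'_++N'_-|$ is nonempty. Pushing forward by any birational morphism $\tau:X\to\mathbb P^2$ gives
$$\deg\tau_*N'_++\deg\tau_*N'_-\ge6.$$
So $\tau_*D$ has a component of degree at least three. The same argument applies to every blow-up of $X$. This proves (2).

### 3.3. The dual Hesse arrangement

The curve
$$(x^3-y^3)(y^3-z^3)(z^3-x^3)=0$$
consists of nine lines $L_0,\dots,L_8$. Its singularities are twelve triple points, four on each line. Let $X$ be the blow-up of these points, and let $E_1,\dots,E_4$ be the exceptional curves over the four points of $L_0$. Using proper transforms, put
$$D=L_0+\dots+L_8+E_1+\dots+E_4.$$

Each $L_i$ is a $(-3)$-curve. Each $E_j$ meets $L_0$ and two other lines, and each of $L_1,\dots,L_8$ meets exactly one $E_j$. So $D$ is a minimal tree with $13=\rho(X)$ components. Diagonalizing its intersection matrix from the tips inwards gives the determinant
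$$(-3)^8\cdot(-\tfrac13)^4\cdot9=27^2\neq0.$$
By Lemma 2.1, $U=X\setminus D$ is a ℚ-homology plane.

Since $\sum L_i\sim-3K_X$, we have $K_X+D\equiv\frac23\sum L_i+\sum E_j$. This is big, because $L_0+\sum E_j$ is the pullback of a line. Moreover,
$$p(U)=K_X^2+K_X\cdot D=-3+9-4=2.$$

The Hessian group, of order $216$, acts on the plane and permutes the nine lines transitively. The stabilizer of $L_0$ has order $24$ and acts faithfully on $U$. This proves (3), and Theorem A. ∎

## 4. A nef model of $2K+D$

In this section $U$ is any ℚ-homology plane of log general type, $(X,D)$ is its minimal completion, and **we assume $\kappa(2K_X+D)\ge0$**.

Let $\psi:X\to Y$ be a birational morphism onto a smooth surface, and put $D_Y=\psi_*D$. A *centre* of $\psi$ is a point of $Y$ over which $\psi$ is not an isomorphism. Call $\psi$ *admissible* if:

- **(a)** every centre is a point of multiplicity two of $D_Y$;
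- **(b)** if a centre $y$ is a node of $D_Y$, then $\psi^{-1}(y)$ is a chain obtained by blowing up nodes of the reduced total transforms of $D_Y$, and exactly one component of this chain is not in $D$.

The identity is admissible. For admissible $\psi$, the divisor $D_Y$ is connected and has only double points, and $Y\setminus D_Y$ is an open subset of $U$. The components of $D_Y$ span $\operatorname{Pic}(Y)\otimes\mathbb Q$, so $D_Y$ is not negative definite.

In (b), the components of the chain that lie in $D$ belong to twigs of $D$. Since $D$ is connected, removing $y$ does not disconnect $D_Y$. Thus:
$$\text{a node that disconnects }D_Y\text{ is never a centre.}\tag{4.1}$$

Write $D_Y=B+\Delta$, where $\Delta$ is the sum of the maximal $(-2)$-twigs of $D_Y$. These twigs are pairwise disjoint, and $B$ is nonzero and connected. By (a) and (4.1), $\psi$ is an isomorphism over a neighbourhood of $\Delta$. So **the connected components of $\Delta$ are also $(-2)$-twigs of $D$.**

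Summing over these twigs $T=T_1+\dots+T_n$, define
$$\Theta=\sum_T\sum_{j=1}^n\frac{j}{n+1}\,T_j,\qquad M=2K_Y+B+\Theta.$$
Then $M$ has degree zero on every component of $\Delta$.

**Proposition 4.1.** *There is an admissible $\psi$ such that:*

1. *$M$ is nef;*
2. *$\#D_Y\le\rho(Y)+p_a(D_Y)$;*
3. *the number of core components of $D$ contracted by $\psi$ is at most the number of tips of $D$ that are $(-2)$-curves.*

*Proof.* Start with the identity. Given an admissible $\psi$ for which $M$ is not nef, we construct a further contraction.

Choose a curve $\Gamma$ with $M\cdot\Gamma<0$. It is not in $\Delta$. Let $\alpha$ be the contraction of $\Delta$ to rational double points. Then $M=\alpha^*\alpha_*(2K_Y+D_Y)$, and a multiple of $\alpha_*(2K_Y+D_Y)$ is effective. Hence $\alpha(\Gamma)^2<0$, which means that $\Gamma+\Delta$ is negative definite.

*The curve $\Gamma$ is a $(-1)$-curve.* If $\Gamma\not\subset D_Y$, this follows from $K_Y\cdot\Gamma<0$ and $\Gamma^2<0$. Suppose $\Gamma\subset B$. Since $D_Y$ is not negative definite, $B\ne\Gamma$, so $\beta:=\Gamma\cdot(B-\Gamma)\ge1$. Adjunction gives
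$$0>M\cdot\Gamma=K_Y\cdot\Gamma+2p_a(\Gamma)-2+\beta+\Theta\cdot\Gamma.\tag{4.2}$$
If $K_Y\cdot\Gamma\ge0$, then $\Gamma$ is a $(-2)$-curve with $\beta=1$ and $\Theta\cdot\Gamma<1$. Each twig meeting $\Gamma$ contributes at least $\frac12$ to $\Theta\cdot\Gamma$, so there is at most one. Then $\Gamma$ itself lies in a $(-2)$-twig, a contradiction. So $K_Y\cdot\Gamma<0$, and $\Gamma$ is a $(-1)$-curve.

*The contraction.* Negative definiteness forces $\Gamma\cdot\Delta\le1$. If $\Gamma$ meets a maximal $(-2)$-twig $T=T_1+\dots+T_n$, it also forces $\Gamma$ to meet $T_1$ or $T_n$. If $\Gamma\cdot\Delta=0$, put $T=0$ and $n=0$. In all cases there is a morphism $\sigma:Y\to Y'$ contracting the chain $\Gamma+T$ to a smooth point $y$.

Let $R\subset Y$ be the proper transform of $D_{Y'}$. The multiplicity of $D_{Y'}$ at $y$ is $R\cdot(\Gamma+T)$. We check that $\sigma\psi$ is admissible. Only the point $y$ needs attention.

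*Case I: $\Gamma\not\subset D_Y$.* The inequality $M\cdot\Gamma<0$ gives $B\cdot\Gamma\le1$. By (P1) and (P3), $\Gamma$ meets $D_Y$ in at least two points. So $B\cdot\Gamma=T\cdot\Gamma=1$, and $\Gamma$ meets $D_Y$ transversally at two smooth points. In particular, $\Gamma+T$ contains no centre of $\psi$, and $R\cdot(\Gamma+T)=2$.

If $\Gamma$ meets $T_1$, then $y$ is a node and (b) holds. Otherwise $n\ge2$ and $\Gamma$ meets $T_n$. The two branches at $y$ are then tangent, so $y$ is not a node.

*Case II: $\Gamma\subset B$.* By (4.2), $\beta\le2$. If $\beta=1$, then $\Gamma$ contains no centre, by (a) and (4.1). It would be a $(-1)$-curve of $D$ with at most two neighbours, contrary to minimality. Hence $\beta=2$, and again $R\cdot(\Gamma+T)=2$. There are three possibilities.

- If $n\ge1$, the proper transform of $D_{Y'}$ is still singular after one blow-up at $y$. So $y$ is not a node.
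- If $n=0$ and $\Gamma$ meets $R$ in one point, then $y$ is not a node, and $\Gamma$ comes from a tip of $D$.
- If $n=0$ and $\Gamma$ meets $R$ in two points, both points are nodes of $D_Y$. At least one is a centre of $\psi$, by minimality of $D$. They cannot both be centres, by (b) and the connectedness of $D$. Hence (b) holds at $y$, and $\Gamma$ comes from a twig of $D$.

So $\sigma\psi$ is admissible. The Picard number drops at each step, so the process ends with $M$ nef.

For (2), note that equality holds on $X$. The number $\#D_Y-\rho(Y)$ increases by one in Case I and is unchanged in Case II. Since $y$ is a double point, $p_a(D_{Y'})\ge p_a(R)+1$. Also $p_a(D_Y)$ equals $p_a(R)$ in Case I and $p_a(R)+1$ in Case II. Thus the inequality is preserved.

For (3), a core component of $D$ can be contracted only as the curve $\Gamma$ in Case II with $n\ge1$. Each such step also contracts a tip of $D$ that is a $(-2)$-curve. ∎

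Fix $\psi$ as in Proposition 4.1. Write $K=K_Y$ and put
$$g=p_a(D_Y)=p_a(B)\ge0,\qquad \lambda=\Theta\cdot B=\sum_T\frac n{n+1},$$
$$\nu=(2K+B)\cdot B,\qquad \chi=\chi(\mathcal O_Y(2K+D_Y)).$$
The divisor $K+D_Y$ is big, so $h^2(2K+D_Y)=h^0(-K-D_Y)=0$. Lemma 2.2 and (P4) give
$$\chi\le h^0(2K+D_Y)\le p(U).\tag{4.3}$$

Since $K\cdot\Delta=0$, Riemann–Roch reads $\chi=K\cdot(K+B)+g$. We also have $B\cdot(K+B)=2g-2$ and $M^2=(2K+B)^2+\lambda$. Together these yield
$$M\cdot K=K^2+\chi-g,\tag{4.4}$$
$$M^2=K^2+3\chi-g-2+\lambda,\tag{4.5}$$
$$4\chi=4+M^2+\nu-\lambda.\tag{4.6}$$

## 5. Proof of Theorem B

If $U$ satisfies (N), the core of $D$ has at most seven components by [Pe, Corollary 1.7].

Otherwise §4 applies. Write $p=p(U)$. We have $M^2\ge0$ and $K^2=10-\rho(Y)$, so (4.3) and (4.5) give
$$\rho(Y)+g\le8+3p+\lambda.$$
By Proposition 4.1(2) and $\lambda\le\#\Delta$,
$$\#B=\#D_Y-\#\Delta\le8+3p.$$

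A core component of $D$ either maps onto a component of $B$ or is contracted. By Proposition 4.1(3) and (P6), at most $2(5-p)$ are contracted. So the core has at most
$$8+3p+2(5-p)=18+p\le22$$
components. By (P5), the core graph has at most $39$ vertices. There are finitely many such trees. ∎

## 6. Proof of Theorem C and Corollary D

Let $C$ be a rational cuspidal curve with $c$ cusps and complement of log general type. Then $c\ge1$. Its minimal embedded resolution $(X^\circ,D^\circ)$ has boundary
$$D^\circ=E+Q_1+\dots+Q_c,$$
where $E$ is the proper transform of $C$ and each $Q_i$ contracts to a smooth point. Each $Q_i$ contains a unique $(-1)$-curve $Z_i$. This curve has three neighbours in $D^\circ$, and it is the only component of $Q_i$ meeting $E$.

So $D^\circ$ is minimal unless $E^2=-1$ and $c\le2$. In that exceptional case, $F=E+Z_1$ is nef, with
$$K_{X^\circ}\cdot F=-2,\qquad D^\circ\cdot F=c+1.$$
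Since $K_{X^\circ}+D^\circ$ is big, this forces $c=2$. Then $(2K_{X^\circ}+D^\circ)\cdot F<0$, so (N) holds. Contracting $E$ gives the minimal completion, and by (2.1) it does not change $K\cdot(K+D)$.

Thus in all cases
$$p(\mathbb P^2\setminus C)=K_{X^\circ}\cdot(K_{X^\circ}+D^\circ)=9-3d+\sum_q\bar M_q.\tag{6.1}$$
The last equality uses $K_{X^\circ}^2=9-\sum\#Q_i$, the identity $K_{X^\circ}\cdot E=-3d+\sum_q\sum_jm_j$, and $K_{X^\circ}\cdot Q_i=s_q-1$ for the divisor $Q_i$ over $q$.

**Lemma 6.1.** *If $\mathbb P^2\setminus C$ violates (N), then $D=D^\circ$, and no component of $D$ has two disjoint $(-2)$-twigs attached to it.*

*Proof.* We have just seen that $D=D^\circ$. Suppose two such twigs are attached to $G$, and let $T,T'$ be their components meeting $G$. The neighbours of $E$ are $(-1)$-curves, so $G\ne E$. Hence $G\subset Q_i$ for some $i$.

Suppose first that both twigs lie in $Q_i$. In the successive contraction of $Q_i$, they are unchanged until $G$ is contracted. At that stage $G$ is a $(-1)$-curve, and $(T+2G+T')^2=0$. This contradicts negative definiteness.

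Otherwise one of the twigs contains $E$. Then $c=1$, this twig is $T=E$, and $G=Z_1$. The divisor $F=E+2G+T'$ is nef, with $K_X\cdot F=-2$ and $D\cdot F\le3$. So $(2K_X+D)\cdot F<0$, which contradicts the failure of (N). ∎

*Proof of Theorem C.* Condition (N) implies (R) by [Pe], and (R) implies $H^2=0$. By (P4), $H^2=0$ gives $0\le p(U)=-h^1$, hence (W). It remains to prove that (W) implies (N).

Suppose that $p(U)=0$ and $\kappa(2K_X+D)\ge0$. Use the model of §4. By (4.3), $\chi\le0$.

**Step 1: $M^2=0$.** Otherwise $M$ is nef and big. Its fractional part has snc support, and $\lceil M\rceil=2K+D_Y$. Kawamata–Viehweg vanishing and Riemann–Roch give
$$0\le\chi(\mathcal O_Y(3K+D_Y))=\chi+M\cdot K.$$
Thus $M\cdot K\ge0$. By (4.4),
$$K^2=M\cdot K-\chi+g\ge0.$$
On a rational surface with $K^2\ge0$, Riemann–Roch shows that $-K$ is effective. Since $M$ is nef, we get $M\cdot K=0$. The Hodge index theorem now gives $K\equiv0$, which is impossible on a rational surface.

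**Step 2: the class $2M$ is integral, and at most four components of $B$ have positive intersection with $M$.** From $M^2=0$ we obtain $2M\cdot K=-M\cdot B$. If $M\cdot B=0$, then $M$ is orthogonal to every component of $D_Y$. So $M\equiv0$, and both claims hold.

Otherwise $M\cdot K<0$. By Riemann–Roch, $|mM|$ has a moving part for sufficiently large and divisible $m$. Let $F$ be an irreducible component of a general member of the moving part. It is nef and satisfies $M\cdot F=0$. The Hodge index theorem gives $F^2=0$ and $M\equiv\gamma F$ with $\gamma>0$. By adjunction, $K\cdot F=-2$. Therefore
$$2\gamma=-M\cdot K=-(2K+B)\cdot K\in\mathbb Z.$$
Moreover $F\cdot\Delta=0$, so $M\cdot F=0$ gives $B\cdot F=4$. Both claims follow.

**Step 3: each component of $B$ meets at most one connected component of $\Delta$.** Recall that $\psi$ is an isomorphism over a neighbourhood of $\Delta$. For the complement of a cuspidal curve, the claim is therefore Lemma 6.1.

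Suppose that $U$ is ℤ-acyclic. By Lemma 2.1, the components of $D$ form a ℤ-basis of the unimodular lattice $\operatorname{Pic}X$. By Step 2, the class of $2\Theta$ is integral. Pulling back to $X$ shows that $2\Theta$ has integer coefficients, so every twig in $\Delta$ has length one.

If two such twigs $T,T'$ met the same component, then $\frac12(T-T')$ would have integer intersection with every component of $D$. By unimodularity it would lie in $\operatorname{Pic}X$. This is impossible, because $T$ and $T'$ belong to a ℤ-basis.

**Step 4: the contradiction.** Let $G$ be a component of $B$. By Step 3, $0\le\Theta\cdot G<1$. So the integer
$$(2K+B)\cdot G=M\cdot G-\Theta\cdot G$$
is greater than $-1$, hence nonnegative. Summing over $G$ gives $\nu\ge0$.

The same inequality gives $M\cdot G\ge\Theta\cdot G>0$ whenever $G$ meets $\Delta$. By Steps 2 and 3, $\Delta$ has at most four connected components, so $\lambda<4$. Now (4.6) gives
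$$4\chi=4+\nu-\lambda>0,$$
contradicting $\chi\le0$. ∎

*Proof of Corollary D.* By (6.1), the equality $\sum\bar M_q=3d-9$ is condition (W). By Theorem C it is equivalent to (N). By [PP2, Theorem 1.2], the curves whose complements satisfy (N) are exactly those on the list. For ℤ-acyclic surfaces, combine Theorem C with the classification of surfaces satisfying (N) in [Pe, Theorem 1.6]. ∎
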